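\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\F}{\mathbb F}
\newcommand{\Fb}{\overline{\mathbb F}}
\newcommand{\E}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\agr}{agr}

\begin{document}

\title{Low-degree testing along arbitrary sets of lines}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11T06, 11G25, 68W20, 94B27}
\keywords{low-degree tests; derandomization; rational functions; Hermitian curves}

\begin{abstract}
We determine how large a set of lines in $\F_q^m$ must be in order that, whatever its structure, the line-point test for degree $k$ along these lines be sound in the high-error regime. Let $q\geq k^2/\delta^{O(1)}$. We prove that, outside a set of lines of density $1/(\delta^{O(1)}q)$, every univariate polynomial of degree at most $k$ having agreement $\delta$ with a given function comes from a short list of global rational functions. It follows that every set of lines above this density that covers the points evenly is a sound test for polynomials of degree $2k$. The order $1/q$ is optimal. The quadratic bound on $q$ is optimal in every characteristic. This answers, for general sets of lines, a question of Harsha, Kopparty, Kumar, Saptharishi, and Sudan.
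\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sect:intro}

This paper is about functions on $\F_q^m$ that resemble polynomials of low degree along some of the lines. We describe such functions as soon as the lines in question make up a fraction of order $1/q$ of all lines, with no hypothesis on how they are arranged. The plane is treated first and the general case is deduced from it. We then apply the description to the derandomization of the line-point low-degree test, and show by examples that its hypotheses have the right order.

We need a few definitions, which are completed in Section~\ref{sect:prelim}. Let $\F=\F_q$ and let $k\geq1$, $m\geq2$ be integers. We write $\cP_k$ for the polynomials of total degree at most $k$ and we set
\[
\cR_k:=\{B/A:\ A\neq0,\ \deg A\leq k,\ \deg B\leq 2k\}.
\]
The \emph{agreement} $\agr(f,\varphi)$ of a function $f:\F^m\to\F$ with a rational function $\varphi$ is the fraction of points at which $\varphi$ is defined and equal to $f$. For a class $\cC$ we put $\agr(f,\cC):=\max_{\varphi\in\cC}\agr(f,\varphi)$. The same notation is used on lines and planes. The \emph{density} of a set $\cL$ of lines is its cardinality divided by the number of all lines in $\F^m$, and the \emph{local agreement} of $f$ along $\cL$ is
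\[
\agr_{\cL}(f):=\E_{\ell\in\cL}\,\agr(f|_\ell,\cP_k).
\]
This is the best acceptance probability of the line-point test when the line is drawn from $\cL$. The test is sound in the high-error regime if even a small local agreement forces agreement with a global object of low degree.

For the set of all lines, the test goes back to Rubinfeld and Sudan~\cite{RS96}. Its high-error soundness was proved by Arora and Sudan~\cite{AS}, and for fields of size linear in $k$ by Harsha, Kumar, Saptharishi, and Sudan~\cite{HKSS}. Smaller sets of lines matter for the length of probabilistically checkable proofs. They are well understood when the local agreement is close to $1$, see \cite{PS,BSVW,GS}, and high-error results are available if lines are replaced with planes, see \cite{RazSafra,MR}. The first high-error result for few lines is due to Harsha, Kopparty, Kumar, Saptharishi, and Sudan~\cite{HKKSS}. They take $m=2$, $q\geq k^2/\eps^{O(1)}$, and for $\cL$ the union of any $1/\eps^{O(1)}$ full parallel classes, and they show that $\agr_\cL(f)\geq\eps$ implies $\agr(f,\cP_{2k})\geq\eps^{O(1)}$. They also exhibit $q^{3/2}$ lines along which the test fails for $k=\eps\sqrt q$, in characteristic at most $1/\eps$. They ask whether such examples exist in large characteristic, and they leave open whether their analysis extends to more variables.

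Our main result concerns individual lines and makes no reference to a set $\cL$.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $0<\delta\leq1/2$, $q\geq k^2/\delta^C$, and $f:\F^m\to\F$. There are a set $\Phi\subset\cR_k$ with $|\Phi|\leq\delta^{-C}$ and a set $\cE$ of lines of density at most $1/(\delta^Cq)$ such that, for every line $\ell\notin\cE$ and every polynomial $g$ of degree at most $k$ on $\ell$ with $\agr(f|_\ell,g)\geq\delta$, some $\varphi\in\Phi$ satisfies
\begin{enumerate}
\item[(i)] $g$ is the restriction of $\varphi$ to $\ell$,
\item[(ii)] $\agr(f,\varphi)\geq\agr(f|_\ell,g)-\delta$.
\end{enumerate}
\end{theorem}

The point is the size of $\cE$. For fixed $\delta$ it is $O(1/q)$, uniformly in $k$ and $m$, whereas the theorem of~\cite{HKSS} gives a fractional power of $k/q$. A bound of this order is false for lists of polynomials, and this is why rational functions appear, see Example~\ref{ex:rational}. The rational functions that are not polynomials turn out to account only for lines through a small set of points, up to a further density $O(1/q)$. This leads to the following statement on the test.

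\begin{theorem}\label{thm:test}
There is an absolute constant $C$ with the following property. Let $0<\delta\leq1/2$, $q\geq k^2/\delta^C$, and let $\cL$ be any set of lines in $\F^m$ of density at least $1/(\delta^Cq)$. Then every $f:\F^m\to\F$ satisfies
\begin{enumerate}
\item[(i)] $\agr(f,\cR_k)\geq\agr_\cL(f)-\delta$.
\end{enumerate}
If in addition the number of lines of $\cL$ through each point is at most $1/\delta$ times its average $|\cL|/q^{m-1}$, then
\begin{enumerate}
\item[(ii)] $\agr(f,\cP_{2k})\geq\agr_\cL(f)-\delta$.
\end{enumerate}
\end{theorem}

A union of parallel classes covers all points equally often. Hence Theorem~\ref{thm:test}~(ii) contains the soundness theorem of~\cite{HKKSS}, removes the parallel classes from its hypotheses, and extends it to every dimension. The order $1/q$ of the density cannot be lowered, see Example~\ref{ex:density}. The next theorem shows that the bound on $q$ cannot be made subquadratic either, however large the characteristic is.

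\begin{theorem}\label{thm:hermitian}
Let $q=r^2$, let $t\geq2$ divide $r+1$, and set $k:=(r+1)/t$. For every $m\geq2$ there are a function $f:\F^m\to\F$ and a set $\cL$ of lines such that
\begin{enumerate}
\item[(i)] $\cL$ has density at least $1/(2\sqrt q)$, and the number of its lines through each point is at most twice the average,
\item[(ii)] $\agr(f|_\ell,\cP_k)\geq1/t$ for every $\ell\in\cL$,
\item[(iii)] $\agr(f,\cR_d)\leq 2td/q$ for every $d\geq k$.
\end{enumerate}
\end{theorem}

For instance, let $p$ be any odd prime, $q=p^2$, and $t=m=2$. We get about $q^{3/2}$ lines, degree about $\sqrt q/2$, local agreement at least $1/2$, and agreement $O(q^{-1/2})$ with all polynomials of degree $O(k)$. These are the parameters reached in~\cite{HKKSS} in characteristic~$2$.

We now outline the proof of Theorem~\ref{thm:main}. In the plane, we interpolate the graphs of many of the univariate polynomials by a surface with boundedly many sheets over $\F^2$. This step follows \cite{AS,HKKSS}. The earlier proofs continue by lifting a root from concurrent or parallel lines, which an arbitrary set of lines need not provide in sufficient number. We count points instead. By the Weil bound, an irreducible component of the surface has hardly more than $q^2$ rational points. If it carries many times $q$ graphs, then almost every two of them must meet. A second interpolation, which profits from these intersections, then produces a surface with a single sheet, that is, a rational function. In higher dimension, a set of lines of density well above $1/q$ keeps about the same density in most planes. We glue the resulting rational functions by normalizing their denominators at one point and by applying the theorem of~\cite{HKSS} to numerators and denominators separately.

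Two limitations should be mentioned. First, Theorem~\ref{thm:test} requires about $q^{2m-3}$ lines. This is optimal for a statement about all sets of lines, but for $m\geq3$ it does not address specially chosen sets of nearly linear size. Second, in Theorem~\ref{thm:hermitian} the number $q$ is a square and the lines do not form full parallel classes. We thus prove no lower bound on $q$ for prime fields, nor for unions of parallel classes in large characteristic.

Section~\ref{sect:prelim} fixes the notation and collects facts on sampling and on lists. Section~\ref{sect:plane} deals with the plane, and Section~\ref{sect:general} contains the proof of Theorem~\ref{thm:main}. Theorem~\ref{thm:test} is proved in Section~\ref{subsect:soundness}, and Theorem~\ref{thm:hermitian} in Section~\ref{subsect:examples} along with two further examples. The estimate for the number of points on a surface is postponed to Section~\ref{sect:appendix}.

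\section{Agreement, sampling, and lists}\label{sect:prelim}

Lines and planes are affine and defined over $\F$, and $\Fb$ is an algebraic closure of $\F$. Random choices are uniform. The letters $c,C,C_1,\dots$ denote absolute constants. Since the parameters $\delta$ and $\eps$ lie in $(0,1/2]$, constant factors can be absorbed in their powers. We often use that a nonzero polynomial of degree $d$ vanishes on at most a fraction $d/q$ of the points.

Let $\varphi=B/A$ be written in lowest terms. We set
\[
W(f,\varphi):=\{x:\ A(x)\neq0,\ B(x)=A(x)f(x)\},
\]
so that $\agr(f,\varphi)$ is the density of $W(f,\varphi)$. The set defined in the same way from an unreduced fraction is contained in $W(f,\varphi)$. A polynomial $g$ on a line $\ell$ is \emph{the restriction of $\varphi$} if $A|_\ell\neq0$ and $B|_\ell=g\,A|_\ell$ as polynomials. Note that the polynomials in $\cR_k$ are the elements of $\cP_{2k}$.

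The first lemma records standard second moment estimates.

\begin{lemma}\label{lem:sampling}
The following hold.
\begin{enumerate}
\item[(i)] Let $W\subset\F^m$ have density $w$ and let $\eta>0$. The lines $\ell$ with $\big||W\cap\ell|/q-w\big|\geq\eta$ have density at most $1/(\eta^2q)$.
\item[(ii)] Let $\cL$ have density $\mu>0$. The planes in which $\cL$ has density less than $\mu/2$ form a fraction at most $8/(\mu q)$ of all planes.
\item[(iii)] Given $n$ distinct lines in $\F^2$, let $d(x)$ be the number of them through $x$. Then $\sum_x(d(x)-n/q)^2\leq nq$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $h:\F^m\to\mathbb R$ have mean zero and let $Th(\ell)$ be its mean on $\ell$. Two distinct random points of a random line form a random pair of distinct points, and $\E_{x\neq y}h(x)h(y)\leq0$. Therefore
\begin{equation}\label{e:variance}
\E(Th)^2\leq q^{-1}\,\E h^2,
\end{equation}
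and (i) follows from Chebyshev's inequality.

For (ii), let $\mu_x$ and $\mu_\Pi$ be the densities of $\cL$ among the lines through $x$ and among the lines in $\Pi$. For $h(x):=\mu_x-\mu$ we have $\E h^2=\E(\mathbf 1_\cL\,Th)\leq(\mu\,\E h^2/q)^{1/2}$ by~\eqref{e:variance}. Thus $\E\mu_x^2\leq\mu^2+\mu/q$. Now pick two independent lines in a random plane. With probability $1/(q+1)$ they have the same direction. Otherwise they are two random distinct lines through a random point. Hence $\E\mu_\Pi^2\leq\mu/(q+1)+\E\mu_x^2$. So $\mu_\Pi$ has mean $\mu$ and variance at most $2\mu/q$, which gives~(ii).

Finally, (iii) follows from $\sum d(x)=nq$ and $\sum d(x)^2\leq nq+n(n-1)$.
\end{proof}

We shall use the soundness of the test along all lines, in the following weak form.

\begin{theorem}[\cite{HKSS}]\label{thm:HKSS}
There is an absolute constant $c\geq1$ such that, for all $m\geq2$, $d\geq1$, $0<\eps\leq1/2$, $q\geq d/\eps^c$, and $f:\F^m\to\F$, if the mean of $\agr(f|_\ell,\cP_d)$ over all lines is at least $\eps$, then $\agr(f,\cP_d)\geq\eps^c$.
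\end{theorem}

The next two lemmas adapt to rational functions the usual passage from agreement to list decoding, see \cite{RazSafra,AS}.

\begin{lemma}\label{lem:size}
Let $0<\gamma\leq1/2$ and $q\geq30k/\gamma^2$. A function $f$ on an affine space of positive dimension has agreement at least $\gamma$ with at most $2/\gamma$ elements of $\cR_k$.
\end{lemma}

\begin{proof}
If $B/A\neq B'/A'$ then the intersection of their agreement sets lies in the zero set of $BA'-B'A$, so it has density at most $3k/q$. With $L:=\lfloor2/\gamma\rfloor+1\leq3/\gamma$ such elements, the union of the agreement sets would have density at least $L\gamma-3kL^2/(2q)>1$.
\end{proof}

\begin{lemma}\label{lem:list}
Let $\cC\subset\cR_k$, $d\leq2k$, $0<\gamma\leq\delta\leq1/2$, $\mu>0$, and $q\geq30k/\gamma^2$. Assume that $\agr(h,\cC)\geq2\gamma$ for every $h:\F^m\to\F$ such that the lines with $\agr(h|_\ell,\cP_d)\geq\delta/2$ have density greater than $\mu$. Given $f:\F^m\to\F$, set $\Phi:=\{\varphi\in\cC:\agr(f,\varphi)\geq\gamma\}$. Then $|\Phi|\leq2/\gamma$ and, for $\ell$ outside a set of density at most $\mu$, every $g\in\cP_d$ on $\ell$ with $\agr(f|_\ell,g)\geq\delta$ is the restriction of an element of $\Phi$.
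\end{lemma}

\begin{proof}
The bound on $|\Phi|$ is Lemma~\ref{lem:size}. Let $S:=\bigcup_{\varphi\in\Phi}W(f,\varphi)$. Let $h$ be equal to $f$ outside $S$ and take independent random values on $S$. Put $N:=q^m$ and $j:=\lceil\gamma N\rceil$. A fixed rational function agrees with $h$ on at least $j$ points of $S$ with probability at most
\begin{equation}\label{e:union}
\binom Njq^{-j}\leq\Big(\frac e{\gamma q}\Big)^j\leq q^{-\gamma N/2}.
\end{equation}
Moreover $\log_q|\cR_k|\leq2(2k+1)^m\leq6kN/q<\gamma N/2$. We may therefore fix $h$ so that every $\varphi\in\cC$ agrees with it on fewer than $\gamma N$ points of $S$. The same is true outside $S$, by the definition of $S$. Thus $\agr(h,\cC)<2\gamma$, and the lines with $\agr(h|_\ell,\cP_d)\geq\delta/2$ have density at most $\mu$.

Suppose that $\agr(f|_\ell,g)\geq\delta$ and that $g\in\cP_d$ is not the restriction of any $\varphi=B/A\in\Phi$. For each such $\varphi$, either $A|_\ell=0$, or $B|_\ell-gA|_\ell$ is a nonzero polynomial of degree at most $3k$. In both cases $g$ and $f$ agree on at most $3k$ points of $W(f,\varphi)$. So $g$ agrees with $h$ on at least $\delta q-6k/\gamma\geq\delta q/2$ points, and $\ell$ is one of the lines above.
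\end{proof}

\section{Low degree along many lines in the plane}\label{sect:plane}

The goal of this section is the following proposition.

\begin{proposition}\label{prop:plane}
There is $C_1$ such that the following holds for $0<\eps\leq1/2$ and $q\geq k^2/\eps^{C_1}$. If $f:\F^2\to\F$ satisfies $\agr(f|_\ell,\cP_k)\geq\eps$ on at least $q/\eps^{C_1}$ lines, then $\agr(f,\cR_k)\geq\eps/2$.
\end{proposition}

The proof has three ingredients. Lemma~\ref{lem:interpolation} places many graphs on one surface. Proposition~\ref{prop:count} in the appendix bounds the number of points on a component of that surface. Lemma~\ref{lem:one-sheet} shows that graphs crowded into so few points come from a rational function.

A \emph{lift} is a pair $\lambda=(\ell,g)$, where $\ell$ is a line in $\F^2$ and $g$ is a polynomial of degree at most $k$ on $\ell$. Its \emph{graph} is $\{(x,g(x)):x\in\ell\}\subset\F^3$. In a \emph{family of lifts} the lines are required to be distinct, so that two graphs have at most one common point. We say that $Q\in\Fb[X,Y,Z]$ \emph{contains} $\lambda$ if $Q(x,g(x))$ is the zero polynomial on $\ell$.

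Interpolation through a random sample of lifts is taken from~\cite{HKKSS}, where a similar argument is also credited to Kominers, Thaler, and Zheng. We check that it needs no structure on the lines.

\begin{lemma}\label{lem:interpolation}
Let $0<\eps\leq1/2$, $t:=\lceil2^{10}/\eps^2\rceil$, and $q\geq t^2k$. Consider a function $f:\F^2\to\F$ and a family of $n\geq8q/\eps$ lifts $(\ell,g)$ with $\agr(f|_\ell,g)\geq\eps$. There is a nonzero $Q\in\F[X,Y,Z]$, of degree at most $t$ in $Z$ and at most $tk$ in $(X,Y)$, that contains at least $n/4$ of these lifts.
\end{lemma}

\begin{proof}
The polynomials with these degree bounds form a space of dimension greater than $t^3k^2/2$, and they have degree at most $2tk$ along any lift. Put $s:=\lfloor t^2k/6\rfloor\geq t^2k/7$. Since $s(2tk+1)\leq t^3k^2/2$, any $s$ lifts are contained in a nonzero polynomial $Q$ of this space.

Let $a(x)$ be the number of graphs through $(x,f(x))$. Call $x$ popular if $a(x)\geq\eps n/(4q)$, and call a lift rich if it agrees with $f$ on at least $\eps q/2$ popular points. The sum of $a(x)$ over the points that are not popular is at most $\eps nq/4$, and each lift that is not rich contributes more than $\eps q/2$ to it. So at least $n/2$ lifts are rich.

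Draw $s$ lifts independently from the family, and fix a rich lift $\lambda$. For each popular $x$ at which $\lambda$ agrees with $f$, let $I_x$ be the indicator of the event that a drawn lift other than $\lambda$ passes through $(x,f(x))$. A single draw does so with probability $p_x=(a(x)-1)/n\geq\eps/(8q)$, because $a(x)\geq2$. As $s\leq q$, we get $\E I_x\geq\eps s/(16q)$, and hence
\[
M:=\E\sum_xI_x\geq\frac{\eps^2s}{32}\geq\frac{\eps^2t^2k}{224}>4tk.
\]
A lift other than $\lambda$ passes through at most one of these points. So for $x\neq y$ we have $\Pr(I_x=I_y=0)=(1-p_x-p_y)^s\leq(1-p_x)^s(1-p_y)^s$. The covariances are thus nonpositive and $\sum I_x$ has variance at most $M$. It follows that $\sum I_x>2tk$ with probability at least $1-4/M\geq1/2$.

We can therefore fix the draws so that $\sum I_x>2tk$ for at least $n/4$ rich lifts. A polynomial $Q$ as above that contains the drawn lifts has more than $2tk$ zeros on the graph of each of these rich lifts, so it contains them.
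\end{proof}

For the rest of this section we set $\eta:=10^{-3}$.

\begin{lemma}\label{lem:one-sheet}
Let $q\geq4k/\eta$ and consider a family of $n\geq q/\eta$ lifts. Assume that a set $\Sigma\subset\F^3$ with $|\Sigma|\leq(1+\eta)q^2$ contains at least $(1-\eta)q$ points of each graph. Then at least $n/3$ of the lifts are restrictions of one element of $\cR_k$.
\end{lemma}

\begin{proof}
We first show that almost all pairs of graphs meet, and that they do so at points of moderate multiplicity. Put $\rho:=n/q$ and let $d(x)$ be as in Lemma~\ref{lem:sampling}~(iii). If $d(x)>2\rho$ then $d(x)\leq2(d(x)-\rho)^2/\rho$. So the sum of $d(x)$ over these points is at most $2nq/\rho\leq2\eta nq$. Let $\Sigma':=\{(x,z)\in\Sigma:d(x)\leq2\rho\}$, and let $a(\sigma)$ be the number of graphs through $\sigma$. We have
\[
(1-3\eta)nq\leq\sum_{\sigma\in\Sigma'}a(\sigma)\leq nq\leq\eta n^2.
\]
By the Cauchy--Schwarz inequality,
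\begin{equation}\label{e:pairs}
\sum_{\sigma\in\Sigma'}a(\sigma)(a(\sigma)-1)\geq\Big(\frac{(1-3\eta)^2}{1+\eta}-\eta\Big)n^2\geq(1-8\eta)n^2.
\end{equation}

Next, draw lifts $\lambda_1,\dots,\lambda_{4k+1}$ independently from the family. For $0\leq i\leq4k$, let $N_i$ be the number of points of the graph of $\lambda_{i+1}$ that lie on the graph of some $\lambda_j\neq\lambda_{i+1}$ with $j\leq i$. Then $N_i\leq i$ and
\[
\E N_i\geq\sum_{\sigma\in\Sigma'}\frac{a(\sigma)}n\Big(1-\Big(1-\frac{a(\sigma)-1}n\Big)^i\Big).
\]
For $\sigma\in\Sigma'$ with $a(\sigma)\geq1$, the number $y:=i(a(\sigma)-1)/n$ is at most $8k/q\leq2\eta$. The last factor is thus at least $y-y^2/2\geq(1-\eta)y$. Together with~\eqref{e:pairs}, this gives
\begin{equation}\label{e:defect}
\E(i-N_i)\leq9\eta i.
\end{equation}

Consider now the polynomials $A(X,Y)Z-B(X,Y)$ over $\F$ with $\deg A\leq k$ and $\deg B\leq2k$. They form a space of dimension $\binom{k+2}2+\binom{2k+2}2$, and they have degree at most $2k$ along any lift. If one of them contains $\lambda_1,\dots,\lambda_i$, then it vanishes at $N_i$ prescribed points of the graph of $\lambda_{i+1}$. Requiring it to contain $\lambda_{i+1}$ as well imposes at most
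\[
(2k+1-N_i)_+\leq(2k+1-i)_++(i-N_i)
\]
further linear conditions. Hence containing $\lambda_1,\dots,\lambda_{4k}$ imposes at most $\binom{2k+2}2+S$ conditions, where $S:=\sum_{i<4k}(i-N_i)$.

By~\eqref{e:defect} we have $\E S\leq72\eta k^2$, so $\Pr(S>k^2/2)\leq144\eta$. We also have $\Pr(N_{4k}\leq2k)\leq18\eta$. So, outside an event of probability at most $36\eta$, the first $4k$ draws are such that $N_{4k}>2k$ for at least half of the choices of $\lambda_{4k+1}$. As $180\eta<1$, we can fix $\lambda_1,\dots,\lambda_{4k}$ with this property and with $S\leq k^2/2<\binom{k+2}2$. Some nonzero $AZ-B$ contains these $4k$ lifts, and then it contains at least $n/2$ lifts of the family.

If $A=0$ then $B$ vanishes on more than $2k$ lines, so $B=0$, a contradiction. Thus $A\neq0$, and $A$ vanishes on at most $k$ lines. The remaining lifts, of which there are at least $n/2-k\geq n/3$, are restrictions of $B/A$.
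\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:plane}]
Choose on each of the $n\geq q/\eps^{C_1}$ given lines a lift having agreement at least $\eps$ with $f$. Let $t$ and $Q$ be given by Lemma~\ref{lem:interpolation} and put $D:=tk$. Since $t\leq2^{11}/\eps^2$, all the numerical inequalities below hold when $C_1$ is large enough.

Factor $Q$ over $\Fb$. A lift contained in $Q$ is contained in an irreducible factor. The factors not involving $Z$ contain at most $D$ lifts altogether, and there are at most $t$ other factors. So one of the latter, say $R$, contains at least $(n/4-D)/t\geq n/(5t)$ lifts. Scale $R$ so that one of its coefficients is $1$, and let $R'$ be obtained by raising its coefficients to the power $q$. Then $R'$ contains the same lifts. If $R'\neq R$, then $R$ and $R'$ are coprime. Their resultant in $Z$ is then a nonzero polynomial of degree at most $2tD$ that vanishes on at least $n/(5t)>2tD$ lines, which is impossible. Hence $R\in\F[X,Y,Z]$.

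Let $\Delta$ and $\Sigma$ be given by Proposition~\ref{prop:count} for $R$. We have
\[
|\Sigma|\leq\Big(1+\frac{3t^2k}{\sqrt q}+\frac{5t^5k^2}q\Big)q^2\leq(1+\eta)q^2.
\]
Discard the at most $2tD$ lines on which $\Delta$ vanishes identically. At least $n/(6t)\geq q/\eta$ lifts contained in $R$ remain, and each of their graphs has at least $q-2tD\geq(1-\eta)q$ points in $\Sigma$. By Lemma~\ref{lem:one-sheet}, at least $n/(18t)$ of them are restrictions of one $\varphi\in\cR_k$.

Each of the corresponding lines has at least $\eps q-k\geq3\eps q/4$ points in $W(f,\varphi)$. If $\agr(f,\varphi)<\eps/2$, then Lemma~\ref{lem:sampling}~(i) allows at most $16(q+1)/\eps^2<n/(18t)$ such lines. Therefore $\agr(f,\varphi)\geq\eps/2$.
\end{proof}

\section{Low degree along many lines in arbitrary dimension}\label{sect:general}

We now prove Theorem~\ref{thm:main}. Most of the work goes into gluing rational functions given on planes. As in the bootstrapping of~\cite{AS}, we decode along the lines through a fixed point. Here this point serves to separate numerators from denominators.

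\begin{proposition}\label{prop:gluing}
There is $C_2$ such that the following holds for $0<\eps\leq1/2$ and $q\geq k^2/\eps^{C_2}$. If $f:\F^m\to\F$ satisfies $\agr(f|_\Pi,\cR_k)\geq\eps$ on at least half of the planes $\Pi$, then $\agr(f,\cR_k)\geq\eps^{C_2}$.
\end{proposition}

\begin{proof}
All lower bounds on $q$ used in this proof hold when $C_2$ is large enough. On each of the given planes fix $B_\Pi/A_\Pi\in\cR_k$, in lowest terms, whose agreement set $W_\Pi\subset\Pi$ with $f$ has density at least $\eps$. A random plane $\Pi$ and a random $x\in\Pi$ are such that $\Pi$ is one of these planes and $A_\Pi(x)\neq0$ with probability at least $(1-k/q)/2\geq1/4$. Fix a point $x_0$ for which this holds for at least a quarter of the planes through $x_0$. Call these planes good, and normalize their fractions by $A_\Pi(x_0)=1$.

We first construct candidates $a,b:\F^m\to\F$ for the denominator and the numerator. For each line $\ell$ through $x_0$, consider the elements of $\cR_k$ on $\ell$ that are defined at $x_0$ and have agreement at least $\eps/2$ with $f|_\ell$. By Lemma~\ref{lem:size} there are at most $4/\eps$ of them. If there is any, choose one at random and write it in lowest terms as $b_\ell/a_\ell$ with $a_\ell(x_0)=1$. This representation is unique. Set $a:=a_\ell$ and $b:=b_\ell$ on $\ell\setminus\{x_0\}$. At all remaining points set $a=b=0$.

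Let $\Pi$ be good and put
\[
V_\Pi:=\{x\in\Pi:\ a(x)=A_\Pi(x),\ b(x)=B_\Pi(x)\}.
\]
The $q+1$ lines of $\Pi$ through $x_0$ cover $W_\Pi$. So at least $\eps(q-1)/2$ of them contain at least $\eps q/2$ points of $W_\Pi$. By B\'ezout's theorem, $A_\Pi$ and $B_\Pi$ have at most $2k^2$ common zeros over $\Fb$. None of these is $x_0$, so each lies on at most one line through $x_0$. We are left with at least $\eps q/4$ lines on which the restrictions of $A_\Pi$ and $B_\Pi$ are coprime and give one of the fractions we chose from. Each of these lines is contained in $V_\Pi\cup\{x_0\}$ with probability at least $\eps/4$. The expected density of $V_\Pi$ in $\Pi$ is therefore at least $\eps^2/32$.

Put $\beta:=\eps^2/256$, and $V_\Pi:=\emptyset$ if $\Pi$ is not good. We fix $a$ and $b$ so that the density of $V_\Pi$, averaged over all planes through $x_0$, is at least $2\beta$. Then $V_\Pi$ has density at least $\beta$ for at least a fraction $\beta$ of these planes.

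A line $\ell$ missing $x_0$ spans with $x_0$ a unique plane $\Pi$. Call $\ell$ suitable if $\Pi$ is good and
\[
|V_\Pi\cap\ell|\geq\beta q/2,\qquad|W_\Pi\cap\ell|\geq\eps q/2.
\]
If $V_\Pi$ has density at least $\beta$, then at least half of the lines of $\Pi$ missing $x_0$ are suitable, by Lemma~\ref{lem:sampling}~(i) applied in $\Pi$. At least half of all lines miss $x_0$. Hence the suitable lines have density at least $\beta/4$.

We now apply Lemma~\ref{lem:list} twice: to $a$ with $\cC=\cP_k$ and $d=k$, and to $b$ with $\cC=\cP_{2k}$ and $d=2k$. In both cases we take
\[
\delta=\beta/2,\qquad\mu=\beta/16,\qquad\gamma=\tfrac12(\beta^2/64)^c,
\]
and the hypothesis of the lemma holds by Theorem~\ref{thm:HKSS}. We obtain two lists, each of at most $2/\gamma$ polynomials on $\F^m$. For a set of suitable lines of density at least $\beta/8$, the polynomial $A_\Pi|_\ell$ is the restriction of a member of the first list and $B_\Pi|_\ell$ is the restriction of a member of the second. One pair $(A,B)$ occurs in this way for a set of lines of density at least $\beta\gamma^2/32$. On each of these lines we have $A\neq0$ and $B=Af$ at every point of $W_\Pi\cap\ell$. A random point of a random line is a random point of $\F^m$, so $\agr(f,B/A)\geq\eps\beta\gamma^2/64\geq\eps^{C_2}$.
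\end{proof}

\begin{proposition}\label{prop:general}
There is $C_3\geq1$ such that the following holds for $0<\eps\leq1/2$ and $q\geq k^2/\eps^{C_3}$. If the lines on which $f:\F^m\to\F$ satisfies $\agr(f|_\ell,\cP_k)\geq\eps$ have density at least $1/(\eps^{C_3}q)$, then $\agr(f,\cR_k)\geq\eps^{C_3}$.
\end{proposition}

\begin{proof}
Let $\mu$ be the density of these lines. For $C_3$ large we have $\mu q\geq16$. By Lemma~\ref{lem:sampling}~(ii), at least half of the planes contain at least $\mu q(q+1)/2\geq q/\eps^{C_1}$ of the lines. On each of these planes $\agr(f|_\Pi,\cR_k)\geq\eps/2$ by Proposition~\ref{prop:plane}. Proposition~\ref{prop:gluing} gives $\agr(f,\cR_k)\geq(\eps/2)^{C_2}\geq\eps^{C_3}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $\eps:=\delta/2$, $\gamma:=\eps^{C_3}/2$, and $\mu:=1/(\eps^{C_3}q)$. By Proposition~\ref{prop:general}, Lemma~\ref{lem:list} applies with $\cC=\cR_k$ and $d=k$. Let $\Phi$ be the resulting list. Let $\cE$ consist of the exceptional lines of that lemma and of the lines $\ell$ such that
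\[
|W(f,\varphi)\cap\ell|/q\geq\agr(f,\varphi)+\delta/2\quad\text{for some }\varphi\in\Phi.
\]
By Lemma~\ref{lem:sampling}~(i), the density of $\cE$ is at most $\mu+8/(\gamma\delta^2q)$. So $\Phi$ and $\cE$ obey the required bounds when $C$ is large. Let $\ell\notin\cE$ and let $g$ be as in the theorem. Then $g$ is the restriction of some $\varphi\in\Phi$, whose denominator has at most $k$ zeros on $\ell$. Hence
\[
\agr(f|_\ell,g)\leq\frac{|W(f,\varphi)\cap\ell|+k}q\leq\agr(f,\varphi)+\delta.\qedhere
\]
\end{proof}

\section{Sets of lines that test polynomials}\label{sect:polynomials}

\subsection{Soundness}\label{subsect:soundness}

To deduce Theorem~\ref{thm:test} we must locate the lines along which a rational function loses its poles.

\begin{lemma}\label{lem:poles}
Let $q\geq12k^2$ and let $\varphi=B/A\in\cR_k$ be in lowest terms, with $A$ nonconstant. Set $Z_\varphi:=\{x\in\F^m:A(x)=B(x)=0\}$. Then
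\begin{enumerate}
\item[(i)] $|Z_\varphi|\leq4k^2q^{m-2}$,
\item[(ii)] the lines that miss $Z_\varphi$ and on which $\varphi$ restricts to a polynomial have density at most $4/q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Two coprime polynomials of degree at most $d$ have at most $d^2q^{m-2}$ common zeros in $\F^m$, see \cite[Lemma~2.2]{CM}. This gives (i).

Call the lines in (ii) special. Call a plane $\Pi$ regular if $A|_\Pi$ is nonconstant and coprime to $B|_\Pi$. We first show that a regular plane contains at most $2q$ special lines. If $\ell$ is special and $A|_\ell$ is nonconstant, then $\ell$ passes through a common zero of $A|_\Pi$ and $B|_\Pi$ over $\Fb$ that is not rational over $\F$. There are at most $2k^2$ such points, and each lies on at most one line defined over $\F$. If $A|_\ell$ is constant, then the direction of $\ell$ is one of the at most $k$ zeros of the leading form of $A|_\Pi$. Suppose that one direction carries more than $k$ such lines, and choose coordinates $(X,Y)$ on $\Pi$ in which they read $Y=\mathrm{const}$. Then $A|_\Pi$ depends on $Y$ only, and no other direction occurs. So there are at most $\max\{q,k^2\}=q$ lines of the second kind, and at most $q+2k^2\leq2q$ in all.

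Next we show that at least half of the planes through a special line $\ell$ are regular. Take as origin a point of $\ell$ at which $A\neq0$. Let $\alpha:=\deg A$, $\beta:=\deg B$, and consider the homogenizations $T^\alpha A(y/T)$ and $T^\beta B(y/T)$. They are coprime, and the coefficient of $T^\alpha$ in the first one is the nonzero constant $A(0)$. Their resultant in $T$, with formal degrees $\alpha$ and $\beta$, is therefore a nonzero form $\rho(y)$ of degree $\alpha\beta\leq2k^2$. Let $\Pi\supset\ell$. A nonconstant common factor of $A|_\Pi$ and $B|_\Pi$ does not vanish at the origin, so its homogenization has a root $T\in\Fb$ for every $y\in\Pi$, and then $\rho$ vanishes on $\Pi$. If $A|_\Pi$ is constant, then the leading form $A_\alpha$ of $A$ vanishes on $\Pi$. Thus the planes through $\ell$ that are not regular lie in the zero set of $\rho A_\alpha$, which has at most $3k^2q^{m-1}$ points. The planes through $\ell$ cut $\F^m\setminus\ell$ into equal parts. So the fraction of them that are not regular is at most $3k^2q^{m-1}/(q^m-q)\leq6k^2/q\leq1/2$.

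Counting the pairs $\ell\subset\Pi$ with $\ell$ special and $\Pi$ regular, we find that the special lines have density at most $2\cdot2q/(q^2+q)\leq4/q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:test}]
Let $C_0$ be the constant of Theorem~\ref{thm:main}, apply that theorem with $\delta/2$ in place of $\delta$, and put $K:=(2/\delta)^{C_0}$. Every $\ell\notin\cE$ satisfies $\agr(f|_\ell,\cP_k)\leq\agr(f,\cR_k)+\delta/2$. The lines of $\cE$ form at most a fraction $K\delta^C$ of $\cL$, which is less than $\delta/2$ for $C$ large. Averaging over $\cL$ gives (i).

For (ii), we add to $\cE$ every line on which some $\varphi\in\Phi\setminus\cP_{2k}$ restricts to a polynomial. By Lemma~\ref{lem:poles}, the enlarged set consists of a set of density at most $5K/q$ and of lines that meet a set of at most $4Kk^2q^{m-2}$ points. Each point lies on at most a fraction $1/(\delta q^{m-1})$ of $\cL$. So the enlarged set contains at most a fraction
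\[
5K\delta^C+\frac{4Kk^2}{\delta q}\leq9K\delta^{C-1}\leq\frac\delta2
\]
of $\cL$, for $C$ large. On any other line, either $\agr(f|_\ell,\cP_k)<\delta/2$, or the function $\varphi$ that Theorem~\ref{thm:main} attaches to a best $g$ is a polynomial. In both cases $\agr(f|_\ell,\cP_k)\leq\agr(f,\cP_{2k})+\delta/2$, and we average again.
\end{proof}

\subsection{Examples}\label{subsect:examples}

We begin with the bound on $q$. The construction relies on the classical fact that a tangent line meets the Hermitian curve only at its point of contact, see for instance~\cite{Hir}. The equation of the curve is thus a perfect power along each tangent, although it is not a power globally.

\begin{proof}[Proof of Theorem~\ref{thm:hermitian}]
Let first $m=2$. For $x,y\in\F^2$ set
\[
\langle x,y\rangle:=x_1y_1^r+x_2y_2^r,\qquad N(x):=\langle x,x\rangle,\qquad H(x):=1+N(x).
\]
The functions $N$ and $H$ take values in $\F_r$. Every nonzero element of $\F_r$ has exactly $r+1$ roots of order $r+1$ in $\F$. In particular we can choose $f:\F^2\to\F$ with $f^t=H$.

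There are $q-r$ directions $u$ with $N(u)\neq0$. For such a $u$, the vector $v:=(u_2^r,-u_1^r)$ is independent of $u$, and $\langle u,v\rangle=0$, $N(v)=N(u)$. Let $\cL$ be the set of the lines $\{\lambda v+su:s\in\F\}$ with $\lambda^{r+1}=-1/N(u)$. It has $(q-r)(r+1)=r^3-r$ elements, so its density is at least $3/(5r)$. Along such a line,
\begin{equation}\label{e:tangent}
H(\lambda v+su)=N(u)s^{r+1}=(\kappa s^k)^t,
\end{equation}
where $\kappa\in\F$ satisfies $\kappa^t=N(u)$. At each point of the line, $f$ therefore equals one of the $t$ polynomials $\zeta\kappa s^k$ with $\zeta^t=1$. This proves (ii).

If $x=\lambda v+su$ then $\langle x,u\rangle=sN(u)$, and~\eqref{e:tangent} gives
\[
H(x)N(u)-\langle u,x\rangle\langle x,u\rangle=0.
\]
For fixed $x$, the left-hand side is a form of degree $r+1$ in $u$, in which the coefficient of $u_iu_j^r$ is the $(i,j)$ entry of $H(x)I-(x_i^rx_j)_{i,j}$. The subtracted matrix has rank at most one, and it is nonzero if $H(x)=0$. So the form is nonzero and $x$ lies on at most $r+1$ lines of $\cL$. The average is $r-1/r\geq(r+1)/2$, which proves (i).

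The partial derivatives $x_1^r$ and $x_2^r$ of $H$ are coprime. So $H$ is squarefree, and it is not the $t$-th power of a rational function. For $B/A\in\cR_d$ with $d\geq k$, the polynomial $B^t-HA^t$ is thus nonzero. It has degree at most $2td$ and it vanishes on $W(f,B/A)$. This proves (iii).

For $m>2$ we compose $f$ and $H$ with the projection onto the first two coordinates, and we take the lines that project onto a line of $\cL$. The number of lines through each point is multiplied by $q^{m-2}$, and the density by a factor at least $1-q^{-2}\geq15/16$. The proofs of (ii) and (iii) are unchanged.
\end{proof}

The next example shows that the order $1/q$ is optimal in both Theorems~\ref{thm:main} and~\ref{thm:test}.

\begin{example}\label{ex:density}
Let $0<\gamma\leq1/2$ and $q\geq30k/\gamma^2$. The union bound based on~\eqref{e:union}, used in one variable, gives $h:\F\to\F$ with $\agr(h,\cR_k)<\gamma$. Set $f(x):=h(x_1)$. Restricting to the lines parallel to the first axis, we see that $\agr(f,\cR_k)<\gamma$. On the other hand, $f$ is constant along every line on which $x_1$ is constant. These lines cover all points equally often and have density $(q^{m-1}-1)/(q^m-1)\geq1/(q+1)$.
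\end{example}

Finally, rational functions cannot be replaced with polynomials in Theorem~\ref{thm:main}, and the additional hypothesis of Theorem~\ref{thm:test}~(ii) cannot be dropped.

\begin{example}\label{ex:rational}
Let $m=2$ and let $c_0,\dots,c_k\in\F$ be distinct. Set $f(x):=x_1^{-1}\prod_{i=0}^k(x_2-c_i)$ if $x_1\neq0$, and $f(x):=0$ otherwise. Along each of the $(k+1)q$ lines $x_2=c_i+sx_1$, the function $f$ coincides with a polynomial of degree at most $k$ except possibly at one point. These lines have density $(k+1)/(q+1)$, which exceeds $1/(\delta^Cq)$ when $k$ is large. However, for a polynomial $P$ of degree at most $d$, with $d\geq k$, the polynomial $x_1P-\prod_i(x_2-c_i)$ is nonzero and has degree at most $d+1$. Hence $\agr(f,\cP_d)\leq(d+2)/q$.
\end{example}

\section{Appendix about rational points on a surface}\label{sect:appendix}

We prove here the estimate of Lang--Weil type used in Section~\ref{sect:plane}. We need it to be effective as soon as $q$ exceeds the square of the degree by a large factor, provided that the degree in one variable is bounded. The general estimates, such as those of~\cite{CM}, require a higher power of the degree. We control the reducible sections with a linear system for approximate roots, following Kaltofen~\cite{Kal}, and we keep track of the two degrees separately.

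\begin{proposition}\label{prop:count}
Let $t,D\geq1$ be integers and $q>2tD$. Let $R\in\F[X,Y,Z]$ be absolutely irreducible, of degree at most $D$ in $(X,Y)$ and of degree between $1$ and $t$ in $Z$. There is a nonzero $\Delta\in\F[X,Y]$ of degree at most $2tD$ such that the set
\[
\Sigma:=\{(x,z)\in\F^2\times\F:\ R(x,z)=0,\ \Delta(x)\neq0\}
\]
satisfies $|\Sigma|\leq q^2+3tDq^{3/2}+5t^3D^2q$.
\end{proposition}

\begin{proof}
Let $p$ be the characteristic and write $R=R_0(X,Y,Z^{p^e})$ with $e\geq0$ maximal. Then $R_0$ is absolutely irreducible and $z\mapsto z^{p^e}$ is a bijection of $\F$. Replacing $R$ with $R_0$, we may assume that $\partial_ZR\neq0$.

Let $\tau:=\deg_ZR$, and let $\Delta$ be the resultant in $Z$ of $R$ and $\partial_ZR$, with formal degrees $\tau$ and $\tau-1$. It is nonzero and has degree at most $(2\tau-1)D$. If $\Delta(x)\neq0$ then $R(x,Z)$ has degree $\tau$ and simple roots. As $q>2tD$, we may assume after a translation that $\Delta(0)\neq0$. By Hensel's lemma there is $z\in\Fb[[X,Y]]$ with $R(X,Y,z)=0$. Set
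\[
R_u(T,Z):=R(T,uT,Z),\qquad z_u(T):=z(T,uT).
\]
In every power of $z_u$, the coefficient of $T^i$ is a polynomial of degree at most $i$ in $u$.

We claim that $R_u$ is irreducible over $\Fb(T)$ for all but at most $4t^2D^2$ values of $u\in\F$. Consider the congruence
\begin{equation}\label{e:system}
G(T,z_u(T))\equiv0\pmod{T^{2tD}}
\end{equation}
as a linear system for the coefficients of a polynomial $G(T,Z)$ with $\deg_TG\leq D$ and $\deg_ZG<\tau$. It has at most $2tD$ unknowns, and its entries are polynomials of degree less than $2tD$ in $u$. Let first $u$ be an indeterminate. Then $R_u$ is irreducible over $\Fb(u,T)=\Fb(X,Y)$. For a nonzero solution $G$ over $\Fb(u)$, the resultant of $R_u$ and $G$ in $Z$ would be a nonzero polynomial in $T$ of degree at most $(2\tau-1)D<2tD$. But this resultant lies in the ideal generated by $R_u$ and $G$, so it is divisible by $T^{2tD}$ by~\eqref{e:system}. Hence the system has only the zero solution over $\Fb(u)$. It thus has a nonzero minor of size equal to the number of unknowns, and this minor has degree at most $4t^2D^2$ in $u$.

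Now let $u\in\F$ be such that this minor does not vanish. The polynomial $R_u$ has degree $\tau$ in $Z$, because $\Delta(0)\neq0$. If it were reducible over $\Fb(T)$, then by Gauss's lemma it would be a product of two elements of $\Fb[T,Z]$ of degree less than $\tau$ in $Z$ and at most $D$ in $T$. One of them would vanish at $z_u$ and would solve~\eqref{e:system}, a contradiction. This proves the claim.

Let $u\in\F$ be such that $R_u$ is irreducible over $\Fb(T)$. Dividing $R_u$ by the greatest common divisor of its coefficients in $\F[T]$, we obtain an absolutely irreducible plane curve over $\F$. Its geometric genus is at most $tD$, as one sees from its closure in $\mathbb P^1\times\mathbb P^1$. The points of $\Sigma$ above the line $Y=uX$ are smooth rational points of this curve. By the Weil bound for its smooth projective model, see \cite[Theorem~5.2.3]{Sti}, there are at most $q+1+2tD\sqrt q$ of them.

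There are at most $q$ lines of this kind. The other lines through the origin, including $X=0$, number at most $5t^2D^2$, and $\Sigma$ has at most $tq$ points above each. Therefore
\[
|\Sigma|\leq q\,(q+1+2tD\sqrt q)+5t^3D^2q\leq q^2+3tDq^{3/2}+5t^3D^2q.\qedhere
\]
\end{proof}

\end{document}
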